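# Semidefinite Relaxations on Sparse Networks: Limiting Values and Optimal Normalization under Arbitrary Degree Heterogeneity

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a random graph of bounded average degree, the values of the standard semidefinite relaxations have been known only up to non-matching bounds, even in the Erdős–Rényi model. We prove that the max-cut, minimum-bisection and community-detection relaxations and the Lovász theta function, divided by the number of nodes, converge in probability. The limits are given by a variational formula on a Galton–Watson tree. The result holds at every average degree, in every degree-corrected block model whose heterogeneity distribution has a finite mean. When there are no communities, the formula says that local algorithms are asymptotically optimal.

The proof treats the dual program as the problem of choosing a diagonal normalization of the adjacency matrix. Our main tool is a sharp spectral bound for normalizations computed from the graph itself, proved by an entropy argument.

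## 1 Introduction

Semidefinite programs (SDPs) are standard tools for finding cuts, communities and independent sets in networks. Let $A$ be the adjacency matrix of a graph with $n$ nodes. For a symmetric matrix $B$, define

$$\mathrm{SDP}(B)=\max\{\langle B,X\rangle: X\succeq0,\ X(i,i)=1\}=\min\{\operatorname{tr}H: H\text{ diagonal},\ H\succeq B\}.\tag{1.1}$$

The choice $B=-A$ gives the Goemans–Williamson relaxation of max-cut [12]. The choice $B=A-(d/n)\mathbf 1\mathbf 1'$, with $d$ the average degree, is used for community detection [13, 16, 19].

A basic problem about these programs has remained open. On the Erdős–Rényi graph $G(n,d/n)$ with $d$ fixed, does $\mathrm{SDP}(B)/n$ converge, and to what? Montanari and Sen [19] showed that the value is $2\sqrt d+o(\sqrt d)$ for large $d$. Javanmard, Montanari and Ricci-Tersenghi [16] studied fixed $d$ by an approximate cavity calculation. For the centered matrix and $d>1$, Fan and Montanari [10] proved

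$$2\sqrt d\Big(1-\frac1{d+1}\Big)-o(1)\le\frac{\mathrm{SDP}(B)}n\le2\sqrt d\Big(1-\frac1{2d}\Big)+o(1).\tag{1.2}$$

They also gave a better lower bound based on harmonic measure. Their lower bounds come from local algorithms, in which each node sees only a ball of bounded radius. They asked how well such algorithms can solve the SDP, and (1.2) guarantees a factor $8/9$. To our knowledge, the existence of the limit and the optimality of local algorithms have both remained open.

Our view of the dual program has a parallel in the work of Ke and Wang [17]. To estimate mixed memberships under severe degree heterogeneity, they treat the diagonal normalization applied before PCA as a quantity to be optimized. They build it from the observed degrees, and they decouple it from the edges in the analysis. Their optimal choice is $H^{-1/2}AH^{-1/2}$, where $H$ contains the regularized degrees.

The minimum in (1.1) is a problem of the same kind. It asks for the cheapest $H$ such that the top eigenvalue of $H^{-1/2}BH^{-1/2}$ is at most one. Regularized degrees give the upper bound in (1.2). We let $H(i,i)$ depend on the degree of $i$, the degrees of its neighbors, and so on to a fixed depth. We show that the best normalization of this kind matches the best local algorithm.

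We obtain four results:

1. Convergence of a class of SDPs, with a formula for the limit.
2. Optimality of local algorithms and of local normalizations.
3. Explicit estimates of the effect of degree heterogeneity. For example, on $G(n,d/n)$ the limit of $\mathrm{SDP}(-A)/n$ is $2\sqrt d-\frac5{4\sqrt d}+O(1/d)$.
4. A sharp spectral bound for data-dependent normalizations at bounded degree.

#### Related literature

Exact SDP values are known for random regular graphs [19] and for constraint problems built from random lifts [20]. They rest on Friedman's theorem and on its extension by Bordenave and Collins [6]. In those models the limiting neighborhood of a node has finitely many possible shapes, which is false for an Erdős–Rényi graph. For the theta function of sparse random graphs, Coja-Oghlan [7] found the order $n/\sqrt d$. For the unrelaxed independent set problem, local algorithms are known to be suboptimal [11].

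Normalization by regularized degrees [21] is closely tied to the Bethe–Hessian [22]. Its spectrum at bounded degree was analyzed by Stephan and Zhu [23] and by Dong and McKenzie [8], who also use the Green's function of the limiting tree. These works study one specific matrix, while we need all local normalizations.

The estimates in [17] require the average degree to grow faster than $\log n$, so they do not apply at bounded degree. Several ideas in our proof have precedents. Conditioning on neighborhoods to obtain a configuration model is due to Bordenave and Caputo [5]. Backhausz and Szegedy [2] combined entropy inequalities with Gaussian smoothing on random regular graphs. Guionnet and Husson [14] controlled extreme eigenvalues of dense matrices by annealed integrals.

Section 2 gives the model and a lower bound, and Section 3 states the main results. Section 4 presents the spectral bound, which is proved in Section 5. Section 6 derives the limit theorem, and Section 7 discusses what remains open. The other proofs are in the appendices.

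## 2 The model, the programs, and a lower bound

### 2.1 The model and its limiting tree

Fix a positive probability vector $\pi\in\mathbb R^K$ and a symmetric, nonnegative, irreducible matrix $P\in\mathbb R^{K\times K}$. Fix a distribution $F$ on $(0,\infty)$ with mean one. Following [17], we call $F$ the heterogeneity distribution. Draw labels and degree parameters $(\sigma_i,\theta_i)$ independently from $\pi\times F$. Given these, the edges of $G$ are independent, with

$$\mathbb P(A(i,j)=1)=\min\{1,\lambda_{ij}\},\qquad\lambda_{ij}=\theta_i\theta_jP(\sigma_i,\sigma_j)/n.\tag{2.1}$$

When $K=1$ we write $P=d$. If also $F=\delta_1$, then $G$ is $G(n,d/n)$. We write $d_i$ for the degree of $i$ and $E$ for the edge set.

Let $(T,o)$ be the following rooted tree. The root has type $(\sigma,\theta)\sim\pi\times F$. The children of a node of type $(k,t)$ have types $(l,t')$ forming a Poisson process of intensity $tt'P(k,l)\pi_lF(dt')$. We then erase the $\theta$'s and keep the labels $\sigma$.

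We use two standard facts [1, 4, 15]. First, for each $R$, the empirical distribution of the labelled balls of radius $R$ in $G$ converges in probability to the law of the ball around $o$. The average degree converges to $\mathbb Ed_o<\infty$, so the degrees are uniformly integrable. Second, such local limits are *unimodular*: for every nonnegative or integrable $g$,

$$\mathbb E\sum_{j\sim o}g(T,o,j)=\mathbb E\sum_{j\sim o}g(T,j,o).\tag{2.2}$$

In particular, a property that holds almost surely at the root holds almost surely at every node.

### 2.2 A class of semidefinite programs

Fix a continuous concave function $\psi$ on $[-1,1]$, real numbers $\alpha,\beta$, and $\gamma_0,\gamma_1\ge0$. Put $f_i=\gamma_0+\gamma_1d_i$ and

$$\Phi_G(v,e)=\sum_{ij\in E}\psi(\langle v_i,v_j\rangle)+\sum_i\big(\alpha\langle e,v_i\rangle-\beta\|v_i\|^2\big)-\frac1n\Big\|\sum_if_iv_i\Big\|^2.$$

Let $\mathrm{OPT}(G)$ be the maximum of $\Phi_G$ over Euclidean vectors with $\|v_i\|\le1$ and $\|e\|=1$.

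**Example 1** *(Cuts and communities).* Take $\psi(t)=\pm2t$ and $\alpha=\beta=0$, and let $B=\pm A-ff'/n$. Adding orthogonal coordinates to make each $\|v_i\|=1$ changes the objective by at most $\sum_if_i^2/n=o_P(n)$. Hence $\mathrm{OPT}(G)=\mathrm{SDP}(B)+o_P(n)$. This covers max-cut ($f=0$), the centered program in (1.2) ($f_i=\sqrt d$), and modularity centering ($f_i=d_i/\sqrt{\mathbb Ed_o}$).

**Example 2** *(Theta function).* Take $\psi(t)=-2|t|$, $\alpha=2$, $\beta=1$ and $f=0$. Then $\mathrm{OPT}(G)$ is the Lovász number $\vartheta(G)$; see Appendix A.5.

### 2.3 Local rules

**Definition 2.1.** A *local rule* has a radius $R$, a dimension $p$ and a unit vector $e\in\mathbb R^p$. From the labelled ball of radius $R$ around a node $i$ of a tree, it computes, invariantly under isomorphisms,

- a vector $m_i\in\mathbb R^p$, and
- a vector $w(i,x)\in\mathbb R^p$ for each node $x$ of the ball.

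We set $w(i,x)=0$ outside the ball. The output is $u_i=m_i\oplus(w(i,x))_x$, so that

$$\langle u_i,u_j\rangle=\langle m_i,m_j\rangle+\sum_x\langle w(i,x),w(j,x)\rangle.$$

The rule is *feasible* if $\|u_i\|\le1$ always. On a graph, we set $u_i=0$ when the ball is not a tree.

A rule never sees $\theta$. When $K=1$ it is a deterministic algorithm that uses the graph alone. It can also be written as a randomized local algorithm in the style of [10], with one shared random index. Let $k$ be uniform on $\{1,\dots,p\}$ and let the $Z_x$ be independent standard normals. Then $\xi_i=\sqrt p\,(m_i+\sum_xZ_xw(i,x))_k$ satisfies $\mathbb E\xi_i\xi_j=\langle u_i,u_j\rangle$.

Define

$$V(u)=\mathbb E\Big[\frac12\sum_{j\sim o}\psi(\langle u_o,u_j\rangle)+\alpha\langle e,m_o\rangle-\beta\|u_o\|^2\Big]-\|\mathbb Ef_om_o\|^2,\qquad\mathsf S(T)=\sup_{u\text{ feasible}}V(u).\tag{2.3}$$

**Proposition 2.1** (Lower bound). *For every feasible local rule, $\Phi_G(u,e\oplus0)/n\to V(u)$ in probability.*

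## 3 The limit, optimal normalization, and the effect of heterogeneity

**Theorem 3.1** (The limit). *Under model (2.1), for every program in Section 2.2,*

$$\mathrm{OPT}(G)/n\longrightarrow\mathsf S(T)\qquad\text{in probability.}$$

Together with Proposition 2.1, this shows that a local rule comes within $\varepsilon n$ of the optimum, for any $\varepsilon>0$. On Erdős–Rényi graphs, the factor $8/9$ thus becomes $1-\varepsilon$ for the rules of Definition 2.1, at every $d$. For $K\ge2$ the theorem needs no condition on the signal strength. The rule then uses the labels, so it evaluates the SDP but is not an estimator.

**Corollary 3.1.** *The minimum-bisection program $\max\{\langle A,X\rangle:X\succeq0,\ X(i,i)=1,\ X\mathbf 1=0\}$, divided by $n$, converges in probability. Its limit is the infimum over $\gamma$ of $\mathsf S(T)$ for $B=A-\gamma^2\mathbf 1\mathbf 1'/n$.*

The dual program can also be solved locally, up to a small additive error.

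**Theorem 3.2** (Optimal normalization). *In Example 1, fix $\varepsilon>0$. There is a bounded nonnegative function of a labelled ball of fixed radius with the following property. Let $H$ be the diagonal matrix of its values at the nodes of $G$. For all large $n$, with probability at least $1-\varepsilon$,*

$$\operatorname{tr}H\le(\mathsf S(T)+\varepsilon)n,\qquad\langle B-H,X\rangle\le\varepsilon n\quad\text{for all }X\succeq0\text{ with }\max_iX(i,i)\le1.$$

Next, we show how the limit depends on the heterogeneity distribution.

**Theorem 3.3** (Max-cut). *Let $K=1$, and let $\mathsf S(d,F)$ be the limit of $\mathrm{SDP}(-A)/n$. There is an absolute constant $C$ such that, for all $d$ and $F$,*

$$\Big|\mathsf S(d,F)-2\sqrt d\int\sqrt t\,dF(t)\Big|\le C.$$

*For the Erdős–Rényi graph, as $d\to\infty$,*

$$\mathsf S(d,\delta_1)=2\sqrt d\Big(1-\frac5{8d}\Big)+O(1/d).$$

Since $\int\sqrt t\,dF<1$ unless $F=\delta_1$, heterogeneity lowers the leading term at a fixed average degree. The constant $5/8$ also appears in the harmonic-measure lower bound of [10]. The matching upper bound is the new part.

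## 4 Spectral analysis of data-dependent normalizations

### 4.1 Truncation and generalized degrees

Consider the multigraph with $\mathrm{Poisson}(\lambda_{ij})$ edges between $i$ and $j$ and $\mathrm{Poisson}(\lambda_{ii}/2)$ loops at $i$. A loop counts twice in the degree. Delete every edge that touches a node of degree greater than $\Delta$, and call the result $G^\Delta$. Apply the same deletion to $T$, and let $T^\Delta$ be the component of the root.

**Lemma 4.1.** *$G^\Delta$ converges locally in probability to $T^\Delta$. There are numbers $\varepsilon_\Delta\to0$ and a coupling such that*

$$\sup_{\|v_i\|\le1,\ \|e\|=1}|\Phi_G-\Phi_{G^\Delta}|\le\varepsilon_\Delta n+o_P(n),\qquad\mathsf S(T^\Delta)\le\mathsf S(T)+\varepsilon_\Delta.$$

**From here to the end of Section 6, $\Delta$ is fixed, and $G,T$ denote $G^\Delta,T^\Delta$.**

Define the *colors* of a node recursively. Let $\chi_0(i)=\sigma_i$. Let $\chi_h(i)$ consist of $\chi_{h-1}(i)$ and the multiset of the colors $\chi_{h-1}$ at the far ends of the half-edges of $i$. For $K=1$, $\chi_1$ is the degree. There are finitely many colors at each depth. On a tree, $\chi_h(i)$ encodes the labelled ball of radius $h$.

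Fix $h\ge1$ and a pair $\kappa=\{c,c'\}$ of colors of depth $h-1$. Let $U_\kappa$ be the set of half-edges leading from color $c$ to color $c'$, and let $U'_\kappa$ be the set leading from $c'$ to $c$. Let $n_\kappa$ be the number of edges they form. The number of half-edges that node $i$ has in each of these sets is a function of $\chi_h(i)$.

**Lemma 4.2** (Decoupling). *Given $(\chi_h(i))_{i\le n}$, the graph $G$ is distributed as follows. Independently for each $\kappa$, join $U_\kappa$ to $U'_\kappa$ by a uniform bijection if $c\ne c'$, and take a uniform perfect matching of $U_\kappa$ if $c=c'$.*

Write $\mathrm{Avg}_\kappa$ for the average over $(a,b)\in U_\kappa\times U'_\kappa$, where a half-edge stands for its node. Classes with $n_\kappa=0$ are omitted. For any numbers $g_i$,

$$\sum_\kappa n_\kappa\mathrm{Avg}_\kappa(g_a+g_b)=\sum_id_ig_i.\tag{4.1}$$

For a family $v=(v_i)$ of vectors, write $\langle v,Bv\rangle=\sum_{i,j}B(i,j)\langle v_i,v_j\rangle$. Let $\Pi_hv$ replace each $v_i$ by the average of $v$ over its $\chi_h$-class. The $\Pi_h$ are increasing orthogonal projections.

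A *node function* is a bounded measurable function of $(T,o)$. An *edge function* is a bounded measurable function of $(T,o,j)$, with $j\sim o$, that is symmetric in $o$ and $j$. Their *depth-$h$ versions* are the conditional expectations given $\chi_h(o)$ and given $(\chi_h(o),\chi_h(j))$, respectively. The second is taken under the finite measure $\mathbb E\sum_{j\sim o}$. On colors of measure zero we use any fixed value in the range.

Depth-$h$ versions can be evaluated on $G$. They converge to the original functions in $L^1$ as $h\to\infty$ (Appendix A.3). A *tree operator* $J$ is an operator on $\ell^2(T)$ with a node function on the diagonal, an edge function on the edges, and zeros elsewhere. Its depth-$h$ version is denoted $J_h$.

### 4.2 Leave-one-out identities on the tree

For edge weights $|\rho_{ij}|<1$ on any graph, define $M(\rho)$ by

$$x'M(\rho)x=\sum_ix_i^2+\sum_{ij\in E}\frac{\rho_{ij}^2(x_i^2+x_j^2)-2\rho_{ij}x_ix_j}{1-\rho_{ij}^2}.\tag{4.2}$$

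Call an edge function $\rho$ *stable* if there are constants $\rho_0<1$ and $c>0$ such that, almost surely on $T$,

- $|\rho|\le\rho_0$ and $M(\rho)\succeq cI$;
- $M(\rho)^{-1}$ has unit diagonal and has entry $\rho_{ij}$ on each edge $ij$.

**Lemma 4.3.** *Let $J\succeq\varepsilon I$ be a tree operator, with $\varepsilon>0$. Put $\Gamma=J^{-1}$, $s_i=\Gamma(i,i)^{-1/2}$, $S=\operatorname{diag}(s_i)$ and $\rho_{ij}=s_is_j\Gamma(i,j)$. Then $J=SM(\rho)S$, the function $\rho$ is stable, and*

$$\mathbb E(\log\Gamma)(o,o)=\mathbb E\Big[\log\big(\Gamma(o,o)\big)+\frac12\sum_{j\sim o}\log(1-\rho_{oj}^2)\Big].\tag{4.3}$$

These are Bethe-type identities; see [3] for (4.3) on periodic trees. We include a proof in Appendix A.4.

### 4.3 The spectral bound

Let $\varrho$ be a symmetric function of two depth-$h$ colors, and write $\varrho_{ij}=\varrho(\chi_h(i),\chi_h(j))$. Define the symmetric matrix $\bar A(\varrho)$ by

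$$x'\bar A(\varrho)x=2\sum_\kappa n_\kappa\mathrm{Avg}_\kappa(\varrho_{ab}x_ax_b).$$

It plays the role of the conditional mean of the weighted adjacency matrix. By (4.1), $\|\bar A(\varrho)\|\le\Delta$ when $|\varrho|\le1$. Its $(i,j)$ entry depends only on $\chi_h(i)$ and $\chi_h(j)$. Hence $\bar A(\varrho)v=0$ whenever $\Pi_hv=0$.

**Theorem 4.1.** *Let $\rho$ be stable, with constants $\rho_0$ and $c$. For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $h\ge1$, $|\varrho|\le\rho_0$ and $\mathbb E\sum_{j\sim o}|\varrho_{oj}-\rho_{oj}|\le\delta$, then on $G$,*

$$\limsup_{n\to\infty}\frac1n\,\mathbb E\max_{\|v_i\|\le1}\Big\{-\big\langle v,(M(\varrho)+\bar A(\varrho))v\big\rangle\Big\}\le\varepsilon.$$

It follows that positivity passes from the tree to the graph, for bounded vectors that average to zero on each color class.

**Corollary 4.1.** *If $J\succeq0$ is a tree operator, then on $G$,*

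$$\lim_{h\to\infty}\limsup_{n\to\infty}\frac1n\,\mathbb E\max_{\|v_i\|\le2,\ \Pi_hv=0}\{-\langle v,J_hv\rangle\}=0.$$

*Proof.* By Lemma 4.3, $J+\varepsilon I=SM(\rho)S$ with $\rho$ stable. Let $S_h,\rho_h$ be the depth-$h$ versions. On $T$, the entries of both $J_h+\varepsilon I$ and $S_hM(\rho_h)S_h$ converge in $L^1$ to those of $J+\varepsilon I$. By local convergence, the expected entrywise $\ell^1$ distance between these two matrices on $G$, divided by $n$, tends to zero as $n\to\infty$ and then $h\to\infty$.

The vectors $S_hv$ are uniformly bounded and satisfy $\Pi_hS_hv=0$. Apply Theorem 4.1 to them, after rescaling, with $\varrho=\rho_h$. The upper limit in the statement is then at most $4\varepsilon$, and $\varepsilon$ is arbitrary. ∎

## 5 Proof of Theorem 4.1: the difficulty, and an entropy argument

### 5.1 The difficulty and the plan

The weights $\varrho_{ij}$ depend on the edges. In [17] this dependence is removed by recomputing the normalization without one row of noise, which changes it very little. At bounded degree, one edge can change the normalization by a constant factor. We therefore freeze the normalization exactly and use the randomness left by Lemma 4.2.

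A union bound over test vectors $x$ would pay for the entropy of $x$. To avoid that cost, we add a small multiple $tx$ to a Gaussian vector with covariance close to $M^{-1}$. We then apply a first-moment inequality to the sum. By (4.3), the inequality is asymptotically an equality at $t=0$. A shift does not change the entropy of the Gaussian vector, and the terms of order $t^2$ give the theorem.

### 5.2 The proof

Write $M=M(\varrho)$ and $\bar A=\bar A(\varrho)$ on $G$. Let $\Lambda_0\ge c$ bound the norm of (4.2) over all multigraphs of degree at most $\Delta$ and all weights bounded by $\rho_0$.

**Step 1: reduction to scalars.** Let $N=M+\bar A$ and $\|v_i\|\le1$. Put $x_i=\langle v_i,Z\rangle$, with $Z$ standard Gaussian, and let $\tilde x_i$ be $x_i$ clipped to $[-L_0,L_0]$. Then $\mathbb E\|x-\tilde x\|^2\le3n/L_0^2$, and so

$$-\langle v,Nv\rangle=-\mathbb E_Z\,x'Nx\le L_0^2\max_{y\in[-1,1]^n}(-y'Ny)+4\|N\|n/L_0.$$

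Since $\|N\|\le\Lambda_0+\Delta$, it suffices to prove the theorem for scalars in $[-1,1]$. Let $x=x(G)$ maximize $-x'Nx$ over $[-1,1]^n$. Fix $t,\eta\in(0,1)$.

**Step 2: a discretized Gaussian kernel.** For $|r|\le\rho_0$, let

$$\phi_r(y,y')=(1-r^2)^{-1/2}\exp\Big(-\frac{r^2(y^2+y'^2)-2ryy'}{2(1-r^2)}\Big).$$

This is the density of a standard normal pair with correlation $r$ relative to an independent pair $(Z,Z')$. A change of measure gives $\mathbb E\phi_r(Z+\mu,Z'+\mu')=e^{r\mu\mu'}$.

Let $[y]$ be $y$ rounded toward zero to the finite set $L^{-1}\mathbb Z\cap[-L,L]$. Put $\phi_r^L(y,y')=\phi_r([y],[y'])$. Choose the integer $L$ so large that, for all $|r|\le\rho_0$:

- **(a)** $\mathbb E|\log\phi_r^L(Y,Y')-\log\phi_r(Y,Y')|\le\eta$ for every Gaussian pair with means in $[-1,1]$ and variances at most $2/c$;
- **(b)** $\mathbb E\phi_r^L(Z+\mu,Z'+\mu')\le e^{r\mu\mu'}+\eta$ for all $|\mu|,|\mu'|\le1$.

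Property (a) can be arranged because $\log\phi_r$ is a quadratic with bounded coefficients. For (b), note that $\phi_r^L\to\phi_r$ uniformly on compact sets, and that both are at most $(1-\rho_0^2)^{-1/2}e^{(y^2+y'^2)/4}$.

**Step 3: a first-moment inequality.** For $y\in\mathbb R^n$, define

$$k_\kappa(y)=\mathrm{Avg}_\kappa\,\phi^L_{\varrho_{ab}}(y_a,y_b),\qquad\Psi(G,y)=\sum_{ij\in E}\log\phi^L_{\varrho_{ij}}(y_i,y_j)-\sum_\kappa n_\kappa\log k_\kappa(y).$$

We claim that for each fixed $y$,

$$\mathbb E\big[e^{\Psi(G,y)}\,\big|\,\chi_h\big]\le(\Delta n+1)^{C_1},\tag{5.1}$$

where $C_1$ does not depend on $n$ or $y$.

Give each half-edge $a$ the letter $(\chi_h(a),[y_a])$, from an alphabet of some fixed size $q$. List the edges of class $\kappa$ in random order, with random orientations if $c=c'$. By Lemma 4.2, the letters read off form independent uniform arrangements of the letters of $U_\kappa$ and of $U'_\kappa$. If $c=c'$, they form a single uniform arrangement.

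A uniform arrangement of $\ell$ letters is an i.i.d. sample from their empirical distribution, conditioned to reproduce that distribution. The conditioning event is a mode of a multinomial law with at most $(\ell+1)^q$ outcomes, so it has probability at least $(\ell+1)^{-q}$. Under i.i.d. sampling, the expected product of $\phi^L$ over the class is exactly $k_\kappa(y)^{n_\kappa}$. Multiplying over the boundedly many classes proves (5.1).

Now let $Y\in\mathbb R^n$ be random, and let $\mathcal D(G)$ be the Kullback–Leibler divergence of its conditional law given $G$ from $N(0,I_n)$. Use the inequality $\mathbb E_{\mathsf P}\Psi\le\mathrm{KL}(\mathsf P\|\mathsf Q)+\log\mathbb E_{\mathsf Q}e^\Psi$. Take $\mathsf P$ to be the law of $(G,Y)$, and $\mathsf Q$ the law of $G$ times $N(0,I_n)$. With (5.1) and $\log k\le k-1$, this gives

$$\mathbb E\Big[\sum_{ij\in E}\log\phi^L_{\varrho_{ij}}(Y_i,Y_j)-\mathcal D(G)\Big]\le\mathbb E\sum_\kappa n_\kappa\big(k_\kappa(Y)-1\big)+O(\log n).\tag{5.2}$$

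**Step 4: the choice of $Y$.** Let $g$ be a polynomial that approximates $1/\max(z,c)$ uniformly on $[-\Lambda_0,\Lambda_0]$, with $1/(2\Lambda_0)\le g\le2/c$ there. Given $G$, take

$$Y\sim N(tx,\Sigma),\qquad\Sigma=g(M).$$

For any $\eta'>0$, we can choose $g$ and then $\delta$ so that, for large $n$,

$$\mathbb E\sum_i|\Sigma(i,i)-1|\le\eta'n,\qquad\Big|\mathbb E\Big[n-\operatorname{tr}(M\Sigma)+\log\det\Sigma-\sum_{ij\in E}\log(1-\varrho_{ij}^2)\Big]\Big|\le\eta'n.\tag{5.3}$$

To see this, divide by $n$ and take three limits.

First, as $n\to\infty$, each term converges to the corresponding expectation at the root of $T$. This follows from local convergence. For the determinant, we approximate $\log g$ uniformly by polynomials.

Second, as $\delta\to0$, we may replace $\varrho$ by $\rho$, uniformly in $h$ and $\varrho$. Indeed, the root entry of a polynomial in $M$ is a Lipschitz function of the weights in a bounded ball. By (2.2) and the degree bound, the expected sum of $|\varrho-\rho|$ over that ball is $O(\delta)$.

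Third, the spectrum of $M(\rho)$ lies in $[c,\Lambda_0]$. As the approximation improves, $g(M(\rho))$ therefore tends to $\Gamma=M(\rho)^{-1}$ in norm. Stability gives $\Gamma(o,o)=1$, and (4.3) gives $\mathbb E(\log\Gamma)(o,o)=\frac12\mathbb E\sum_{j\sim o}\log(1-\rho_{oj}^2)$. Both limits are thus zero, which proves (5.3).

**Step 5: the left side of (5.2).** We have

$$\mathcal D(G)=\tfrac12\big(\operatorname{tr}\Sigma+t^2\|x\|^2-n-\log\det\Sigma\big),$$

$$\sum_{ij\in E}\log\phi_{\varrho_{ij}}(Y_i,Y_j)=-\tfrac12\sum_{ij\in E}\log(1-\varrho_{ij}^2)-\tfrac12Y'(M-I)Y.$$

Take expectations, and use (a) and the second bound in (5.3). The left side of (5.2) is at least

$$-\tfrac{t^2}2\,\mathbb E\,x'Mx-(\Delta\eta+\eta')n.\tag{5.4}$$

**Step 6: the right side of (5.2).** If $a$ and $b$ are at distance greater than $\deg g$, then $Y_a$ and $Y_b$ are independent given $G$. The function $\phi^L$ is bounded. The total variation distance between $N(0,s)$ and $N(0,1)$ is $O(|s-1|)$. Hence (b) gives

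$$\mathbb E\big[\phi^L_{\varrho_{ab}}(Y_a,Y_b)\,\big|\,G\big]\le e^{t^2\varrho_{ab}x_ax_b}+\eta+C_L\big(|\Sigma(a,a)-1|+|\Sigma(b,b)-1|\big),$$

where $C_L$ depends only on $L$ and $\rho_0$.

The remaining pairs form a fraction $O(1/n_\kappa)$ of $U_\kappa\times U'_\kappa$, so they contribute $O(1)$ in total. Use $e^z\le1+z+z^2$ for $|z|\le1$, together with (4.1) and (5.3). The right side of (5.2) is at most

$$\tfrac{t^2}2\,\mathbb E\,x'\bar Ax+\Delta\big(t^4/2+\eta+C_L\eta'\big)n+o(n).\tag{5.5}$$

Choose $\eta'=\eta/(1+\Delta C_L)$. Combining (5.4) and (5.5),

$$\limsup_n\frac1n\,\mathbb E\{-x'(M+\bar A)x\}\le\Delta t^2+\frac{2(2\Delta+1)\eta}{t^2}.$$

Take $t$ small, and then $\eta$ small. ∎

## 6 Proofs of Theorems 3.1 and 3.2

By Proposition 2.1 and Lemma 4.1, Theorem 3.1 reduces to the upper bound $\mathrm{OPT}(G)\le\mathsf S(T)n+o_P(n)$ for the truncated graph and tree. Both $\mathrm{OPT}(G)/n$ and $\mathsf S(T)$ are Lipschitz in $\psi$ for the uniform norm. By piecewise linear interpolation, we may therefore assume

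$$\psi(t)=\min_{(a,b)\in\mathcal P}(b-2at),$$

where $\mathcal P$ is the convex hull of finitely many points. This formula defines a Lipschitz function on all of $\mathbb R$.

### 6.1 Choosing the normalization on the tree

We first replace the norm constraint by a penalty. Let $u$ be any local rule. It is bounded, since there are finitely many balls of a given radius. Put $r_i=\max(1,\|u_i\|)$. The rule $\bar u_i=u_i/r_i$ is feasible, and

$$|\langle u_i,u_j\rangle-\langle\bar u_i,\bar u_j\rangle|\le r_ir_j-1\le\tfrac12(r_i^2-1)+\tfrac12(r_j^2-1).$$

Also $\|m_i-\bar m_i\|\le r_i^2-1=\|u_i\|^2-\|\bar u_i\|^2$, and

$$\|\mathbb Ef_o\bar m_o\|^2-\|\mathbb Ef_om_o\|^2\le2\|\mathbb Ef_o\bar m_o\|\,\|\mathbb Ef_o(m_o-\bar m_o)\|.$$

Hence there is a constant $\Lambda$ such that every local rule satisfies

$$V(u)-\Lambda\,\mathbb E(\|u_o\|^2-1)_+\le V(\bar u)\le\mathsf S(T).\tag{6.1}$$

Let $\mathcal N$ be the set of triples $(\nu,a,b)$, where $\nu$ is a node function with values in $[0,\Lambda]$ and $(a,b)$ is an edge function with values in $\mathcal P$. This set is convex and weakly compact in $L^2$. For such a triple, let $J$ be the tree operator with $J(i,i)=\nu_i+\beta$ and $J(i,j)=a_{ij}$. Put

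$$C_0=\mathbb E\Big[\nu_o+\frac12\sum_{j\sim o}b_{oj}\Big],\qquad Q(u)=\alpha\,\mathbb E\langle e,m_o\rangle-\|\mathbb Ef_om_o\|^2-\mathbb E\sum_jJ(o,j)\langle u_o,u_j\rangle.$$

The function $\mathcal L=C_0+Q(u)$ is affine and weakly continuous on $\mathcal N$. Minimizing pointwise shows that its minimum over $\mathcal N$ is the left side of (6.1).

Given two rules and $s\in[0,1]$, form the rule with outputs $\sqrt s\,u^1\oplus\sqrt{1-s}\,u^2$ and unit vector $\sqrt s\,e^1\oplus\sqrt{1-s}\,e^2$. Its function $\mathcal L$ is the corresponding convex combination of the two original functions.

Ky Fan's minimax theorem [9] states that $\min\sup=\sup\min$ for a family of continuous convex functions on a compact convex set, provided the family is closed under convex combinations. We conclude that some triple in $\mathcal N$ satisfies

$$C_0+Q(u)\le\mathsf S(T)\qquad\text{for every local rule }u.\tag{6.2}$$

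Fix this triple. We claim that $J\succeq0$ almost surely.

For a polynomial $g$, apply (6.2) with $m=0$ and $w(i,x)=\lambda\,g(J_h)(i,x)$. Let $\lambda\to\infty$ and then $h\to\infty$. This gives $\mathbb E\,(Jg(J)^2)(o,o)\ge0$. Since $g$ is arbitrary, the expected spectral measure of $J$ at the root is supported on $[0,\infty)$. By unimodularity, almost surely the spectral measure at every node is supported there. This proves the claim.

### 6.2 Using the normalization on the graph

Evaluate the depth-$h$ versions of $(\nu,a,b)$ on $G$. They still take values in $[0,\Lambda]$ and $\mathcal P$. Bound $\psi(t)$ by $b-2at$ on each edge, and add the nonnegative terms $\nu_i(1-\|v_i\|^2)$. Uniformly over feasible $(v,e)$, we get

$$\Phi_G(v,e)\le nC_0+o_P(n)+Q_n(v),\qquad Q_n(v)=\alpha\sum_i\langle e,v_i\rangle-\frac1n\Big\|\sum_if_iv_i\Big\|^2-\langle v,J_hv\rangle.\tag{6.3}$$

The increments $(\Pi_{k+1}-\Pi_k)v$ are orthogonal. Hence some $k\in[h,2h)$ satisfies $\|(\Pi_{k+1}-\Pi_k)v\|^2\le n/h$. Write $m=\Pi_kv$ and $v^\perp=v-m$. Then $\|m_i\|\le1$, $\|v_i^\perp\|\le2$ and $\Pi_hv^\perp=0$.

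Since $f_i$ is a function of $\chi_1(i)$, the first two terms of $Q_n$ are the same at $v$ and at $m$. Since $(J_hm)_i$ is a function of $\chi_{k+1}(i)$,

$$|\langle v^\perp,J_hm\rangle|=|\langle(\Pi_{k+1}-\Pi_k)v,J_hm\rangle|\le Cn/\sqrt h,$$

with $C$ independent of $h$. Therefore

$$Q_n(v)\le Q_n(m)+2Cn/\sqrt h-\langle v^\perp,J_hv^\perp\rangle.\tag{6.4}$$

The last term is controlled by Corollary 4.1.

The vector $m_i$ is a function of $\chi_k(i)$. Extend this function by zero to colors absent from $G$. Together with $e$, it defines a local rule with $w=0$, which we also call $m$. The frequencies of the finitely many colors of depth $2h$ converge in probability. So, uniformly over all such rules with $\|m_i\|\le1$,

$$Q_n(m)/n\le Q(m)+\mathbb E\sum_j|J(o,j)-J_h(o,j)|+o_P(1).$$

Combining this with (6.4), we obtain, for every $\varepsilon>0$,

$$\lim_{h\to\infty}\limsup_{n\to\infty}\mathbb P\Big(\max_{v,e}Q_n(v)/n>\sup_uQ(u)+\varepsilon\Big)=0.\tag{6.5}$$

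Equations (6.2), (6.3) and (6.5) prove Theorem 3.1. ∎

For Theorem 3.2, we have $b=0$ and $\alpha=\beta=0$, so $Q$ is homogeneous of degree two. Then (6.2) forces $\sup_uQ(u)=0$ and $\mathbb E\nu_o\le\mathsf S(T)$. Let $H$ carry the depth-$h$ version of $\nu$ on its diagonal. Then $Q_n(v)=\langle v,(B-H)v\rangle$, and (6.5) gives the claim for the truncated multigraph.

For the original graph, compute $H$ from its own truncation. By Appendix A.2, this changes only $o_P(n)$ entries of $H$. Lemma 4.1, with $\Delta$ large, completes the proof. ∎

## 7 Discussions

Choosing the normalization as a function of the graph closes the gap between local algorithms and dual certificates. The argument uses only local convergence and the invariance in Lemma 4.2. This is why a finite mean is the only condition on the heterogeneity distribution.

Several questions remain. The limit (2.3) is variational. We have neither a closed form nor a rate of convergence in $n$ or in the radius. We also do not know whether the shared random index in Section 2.3 can always be removed.

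For block models, Theorem 3.1 shows that the SDP value separates from its null value at order $n$ exactly when the two constants $\mathsf S$ differ. We have not evaluated the resulting threshold, for which [16] gives predictions. Finally, our programs constrain inner products only along edges. Constraints on all pairs or triples of nodes are not covered.

## Appendix A. Supplementary proofs

### A.1 Proof of Proposition 2.1

The edge and node terms of $\Phi_G/n$ are averages of functions of bounded-radius balls, each at most $C(1+d_i)$ in absolute value. The same holds for $n^{-1}\sum_if_im_i$. They converge by local convergence and uniform integrability.

The remaining part of the centering term is at most $n^{-2}\sum f_if_j$, summed over pairs at distance at most $2R$. Ball sizes are tight, so such pairs form a fraction $o_P(1)$ of all pairs. By uniform integrability of $f$, this term is $o_P(1)$. ∎

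### A.2 Proof of Lemma 4.1

A $\mathrm{Bernoulli}(\min\{1,\lambda\})$ variable and a $\mathrm{Poisson}(\lambda)$ variable can be coupled with expected absolute difference at most $2\min(\lambda,\lambda^2)$. Let $W=\theta_1\theta_2P(\sigma_1,\sigma_2)$. Summing over pairs gives at most $n\,\mathbb E\min(W,W^2/n)$, which is $o(n)$ by dominated convergence. There are $o_P(n)$ loops, because $\max_i\theta_i=o_P(n)$.

Thus the graph and the multigraph differ in $o_P(n)$ edges. One edge affects at most $2\Delta+1$ edges of the truncation, so the truncations also differ in $o_P(n)$ edges. Truncation is a local operation, so both have the local limit $T^\Delta$.

It follows that $G$ and $G^\Delta$ differ in at most $\zeta_\Delta n+o_P(n)$ edges, where $\zeta_\Delta=\mathbb E(d_o-d_o^\Delta)\to0$. Each edge term is bounded. The centering terms differ by at most $\|f-f^\Delta\|_1(\|f\|_1+\|f^\Delta\|_1)/n$. This proves the first inequality.

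A rule for $T^\Delta$ is also a rule for $T$, with radius larger by one. By the same estimates, its two values differ by $O(\zeta_\Delta)$. ∎

### A.3 Proof of Lemma 4.2, and convergence of depth-$h$ versions

Condition also on $\theta$ and on the deleted edges. Consider any multigraph in which each node has the prescribed number of half-edges leading to each prescribed $\chi_{h-1}$-class. By induction on the depth, its colors $\chi_0,\dots,\chi_h$ are the prescribed ones. It has the prescribed degrees, so it is also compatible with the deleted edges.

Suppose it has multiplicities $A_{ij}$ and $\ell_i$ loops at $i$. Its conditional probability is proportional to

$$\prod_{i<j}\frac{\lambda_{ij}^{A_{ij}}}{A_{ij}!}\prod_i\frac{\lambda_{ii}^{\ell_i}}{2^{\ell_i}\ell_i!}.$$

The product of the $\lambda$'s depends only on the degrees and on the edge counts between labels, so it is constant. The remaining factor is proportional to the number of matchings that produce the multigraph. ∎

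For node functions, convergence of the depth-$h$ versions is martingale convergence. For edge functions, we must also check that $(\chi_h(o),\chi_h(j))$ determines both sides of the edge $oj$ to depth $h$. By induction it determines the side of $j$ to depth $h-1$. Removing one branch of that shape from the ball around $o$ gives the side of $o$ to depth $h$. The other side is symmetric.

### A.4 Proof of Lemma 4.3

Leave out the edge $oj$. Let $g_{jo}$ be the $(j,j)$ entry of the inverse of $J$ restricted to the side of $j$. Schur complements give

$$\frac1{\Gamma(o,o)}=J(o,o)-\sum_{j\sim o}J(o,j)^2g_{jo},\qquad\Gamma_{[oj]}^{-1}=\begin{pmatrix}1/g_{oj}&J(o,j)\\J(o,j)&1/g_{jo}\end{pmatrix},$$

where $\Gamma_{[oj]}$ is the $2\times2$ block of $\Gamma$ on $\{o,j\}$. Inverting this block directly yields

$$J(o,j)=-\frac{s_os_j\rho_{oj}}{1-\rho_{oj}^2},\qquad g_{jo}=\frac{1-\rho_{oj}^2}{s_j^2},\qquad J(o,o)=s_o^2\Big(1+\sum_{j\sim o}\frac{\rho_{oj}^2}{1-\rho_{oj}^2}\Big).$$

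This says $J=SM(\rho)S$, so $M(\rho)^{-1}=S\Gamma S$. The spectra of $\Gamma$ and of its blocks lie in a fixed compact subset of $(0,\infty)$. Hence $\rho$ is stable.

For (4.3), replace $J$ by $J+zI$, with $z\ge0$. By (2.2), the right side of (4.3) equals

$$\mathbb E\Big[(1-d_o)\log\big(\Gamma(o,o)\big)+\frac12\sum_{j\sim o}\log\det\Gamma_{[oj]}\Big].$$

Let $\dot\Gamma=-\Gamma^2$ be the derivative of $\Gamma$ in $z$. By (2.2) and the formulas above, the derivative of this expression is

$$\mathbb E\Big[s_o^2\Big(1-d_o+\sum_{j\sim o}\frac1{1-\rho_{oj}^2}\Big)\dot\Gamma(o,o)+\sum_{j\sim o}J(o,j)\dot\Gamma(j,o)\Big]=\mathbb E\big((J+zI)\dot\Gamma\big)(o,o)=-\mathbb E\Gamma(o,o).$$

The left side of (4.3) has the same derivative. Both sides equal $-\log z+o(1)$ as $z\to\infty$, so they agree at $z=0$. ∎

### A.5 Example 2 and Corollary 3.1

By [18, Theorem 5], $\vartheta(G)$ is the maximum of $\sum_i\langle e,y_i\rangle^2$ over unit vectors with $y_i\perp y_j$ on edges. Taking $v_i=\langle e,y_i\rangle y_i$ shows that $\mathrm{OPT}\ge\vartheta$.

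Conversely, given $v$, add one coordinate for each edge $ij$ to cancel $\langle v_i,v_j\rangle$. This raises each of $\|v_i\|^2$ and $\|v_j\|^2$ by $|\langle v_i,v_j\rangle|$, so the objective is unchanged. The inequality $2\langle e,v_i\rangle-\|v_i\|^2\le\langle e,v_i/\|v_i\|\rangle^2$ for $v_i\neq0$ now gives $\mathrm{OPT}\le\vartheta$.

For Corollary 3.1, let $B_\gamma=A-\gamma^2\mathbf 1\mathbf 1'/n$. The bisection value is at most $\mathrm{SDP}(B_\gamma)$. Let $v$ be optimal unit vectors for $B_\gamma$, with average $\bar v$. Comparison with $X=I$ gives $\gamma^2n\|\bar v\|^2\le2|E|+\gamma^2$. So $\|\bar v\|\le\delta:=\sqrt{\mathbb Ed_o+1}/\gamma$ with probability tending to one.

The vectors $(v_i-\bar v)/(1+2\delta)$ sum to zero. For small $\delta$, each falls short of unit squared norm by between $\delta$ and $6\delta$. For large $n$, we can supply the missing lengths in two new coordinates, as the sides of a closed polygon. The resulting vectors are feasible for the bisection program, and each inner product has changed by $O(\delta)$. Thus the two values differ by $O(\delta|E|)$. Apply Theorem 3.1 and let $\gamma\to\infty$. ∎

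## Appendix B. Proof of Theorem 3.3

**Upper bound.** Work first with the truncated graph and tree. Put $z_i=(d_i+1)^{-1/2}$ and $\rho_{ij}=-\sqrt{z_iz_j}$. On edges, $\rho_{ij}^2\le1/2$.

We check that $\rho$ is stable. Root the tree at any node $o$. For a node $j$ with parent $i$, put $N(j,i)=\rho_{ij}$ and $D(j,j)=1-\rho_{ij}^2$. Put $D(o,o)=1$, and let all other entries be zero. Then

$$M(\rho)=(I-N)'D^{-1}(I-N).$$

The columns of $N^\ell$ have disjoint supports. Each interior node $k$ of a path contributes a factor $1/(d_k+1)$ to its squared weight. Hence $\|N^\ell\|^2\le\Delta(\Delta/(\Delta+1))^{\ell-1}$. So $M(\rho)^{-1}=(I-N)^{-1}D(I-N')^{-1}$ is uniformly bounded. Its $(o,o)$ entry is $1$ and its $(o,j)$ entry is $\rho_{oj}$ for $j\sim o$, as required.

Apply Theorem 4.1 with $h=1$ and $\varrho=\rho$, setting $\varrho=0$ for the color of isolated nodes. Since $K=1$, there is a single class $\kappa$, and the product form of $\rho$ gives $\bar A(\rho)\preceq0$. Hence $\langle x,M(\rho)x\rangle\ge-o_P(n)$ uniformly over families of vectors $x_i$ with a fixed norm bound.

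For unit vectors $v_i$, take $x_i=\sqrt{(1-z_i^2)/z_i}\;v_i$. Use the identity $z_j(1-z_i^2)+z_i(1-z_j^2)=(z_i+z_j)(1-z_iz_j)$ in (4.2). We obtain

$$-2\sum_{ij\in E}\omega_{ij}\langle v_i,v_j\rangle\le\sum_i\frac{2d_i}{\sqrt{d_i+1}}+o_P(n),\qquad\omega_{ij}=\frac{\sqrt{(1-z_i^2)(1-z_j^2)}}{1-z_iz_j}.$$

Moreover,

$$0\le1-\omega_{ij}\le1-\omega_{ij}^2=\frac{(z_i-z_j)^2}{(1-z_iz_j)^2}\le4(z_i-z_j)^2.$$

Let $n\to\infty$ and then $\Delta\to\infty$. By Lemma 4.1 and dominated convergence, on the original tree,

$$\mathsf S(d,F)\le\mathbb E\frac{2d_o}{\sqrt{d_o+1}}+4\,\mathbb E\sum_{j\sim o}(z_o-z_j)^2.\tag{B.1}$$

**Lower bound.** Let $p_o(x)$ be the probability that a non-backtracking random walk from $o$, killed at dead ends, visits $x$. Fix $\ell\ge2$. Take $m=0$ and

$$w(o,x)=(-1)^k\sqrt{p_o(x)/\ell}\qquad\text{when }k=\operatorname{dist}(o,x)\in[1,\ell].$$

This rule is feasible, and $w(o,x)w(j,x)\le0$ whenever $j\sim o$.

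Suppose $x$ lies on the side of $j$, at distance $k\in[1,\ell-1]$ from $j$. Let $q_x$ be the probability that the walk reaches $x$ after the step from $o$ to $j$. Then $p_o(x)=q_x/d_o$ and $p_j(x)=q_x(1-1/d_j)$.

Since $K=1$, the subtrees below the root are independent Galton–Watson trees, independent of $d_o$. Their nodes have the size-biased degree law $\mathbb P(D_*=r)=r\,\mathbb P(d_o=r)/d$. Put $q=\mathbb P(D_*=1)$. Given $d_o$ and $d_j\ge2$, the expected sum of $q_x$ at distance $k$ is $(1-q)^{k-1}\ge1-\ell q$. By (2.2), the side of $o$ contributes the same total. Hence

$$\mathsf S(d,F)\ge2\,\mathbb E\sqrt{d_o}\cdot\mathbb E\sqrt{1-1/D_*}\cdot(1-1/\ell)(1-\ell q).\tag{B.2}$$

**General $F$.** By (2.2), the last term of (B.1) is at most $8\,\mathbb E[d_oz_o^2]\le8$. So $\mathsf S\le2\mathbb E\sqrt{d_o}+8$.

In (B.2), we have $q\le\mathbb E(1/D_*)\le1/d$ and $\mathbb E\sqrt{d_o}\le\sqrt d$. For $d\ge4$, taking $\ell=\lceil\sqrt d\rceil$ gives $\mathsf S\ge2\mathbb E\sqrt{d_o}-C$. For $d<4$ this is trivial.

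Finally, $d_o$ is $\mathrm{Poisson}(d\theta)$ given $\theta$, so $\mathbb E|\sqrt{d_o}-\sqrt{d\theta}|\le1$. The first claim follows.

**The case $F=\delta_1$.** Now $d_o$ and $D_*-1$ are $\mathrm{Poisson}(d)$. Taylor expansion and Poisson tail bounds give

$$\mathbb E\frac{2d_o}{\sqrt{d_o+1}}=2\sqrt d-\frac5{4\sqrt d}+O(d^{-3/2}),\qquad\mathbb E\sum_{j\sim o}(z_o-z_j)^2=2d\operatorname{Var}\big((D_*+1)^{-1/2}\big)=O(1/d),$$

$$\mathbb E\sqrt{d_o}=\sqrt d\Big(1-\frac1{8d}+O(d^{-2})\Big),\qquad\mathbb E\sqrt{1-1/D_*}=1-\frac1{2d}+O(d^{-2}).$$

Insert these in (B.1) and (B.2), with $q=e^{-d}$ and $\ell=\lceil d^2\rceil$. This proves the second claim. ∎
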